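\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\wri}{\mathrm{wr}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title[Convexity and right-handedness]{Convexity and right-handedness of Reeb flows on the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hamiltonian flow on every strictly convex hypersurface in $\R^4$ is right-handed in the sense of Ghys. The same holds for every dynamically convex Reeb flow on the three-sphere with positive mean rotation. We also construct a smooth dynamically convex contact form whose Reeb flow is not right-handed, which answers a question of Hryniewicz, Salom\~ao, and Siefring. The proofs use Nielsen--Thurston theory, pseudoholomorphic curves, and a renormalization of twist maps. As an application, we obtain invariant global surfaces of section with arbitrary symmetric boundary in several classical Hamiltonian systems.
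\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is concerned with the linking of trajectories of Reeb flows on the tight three-sphere. Let $\lambda$ be a tight contact form on $S^3$, with contact structure $\xi$ and Reeb vector field $R$. We orient $S^3$ by $\lambda\wedge d\lambda$ and fix a global trivialization of $\xi$. Periodic orbits are simply covered unless we say otherwise. A periodic orbit $P$ has a self-linking number $sl(P)$ and a \emph{rotation number} $\rot(P)$, the mean number of turns per period of the linearized flow on $\xi$. The form $\lambda$ is \emph{dynamically convex} if $\rot(P)>1$ for all $P$, or equivalently, if all Conley--Zehnder indices are at least $3$.

A \emph{global surface of section} is a compact embedded surface bounded by periodic orbits, whose interior is transverse to $R$ and is met by all other trajectories in the future and in the past. Hofer, Wysocki, and Zehnder \cite{HWZ} showed that strictly convex hypersurfaces in $\R^4$ are dynamically convex, and that dynamically convex flows have disk-like global surfaces of section. By Hryniewicz \cite{Hr}, every unknotted orbit with $sl=-1$ bounds one. Frauenfelder and Kang \cite{FK} and Kim \cite{Ki} found such disks which are invariant under an anti-contact involution.

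Ghys \cite{Gh} singled out a property which yields global surfaces of section with any prescribed boundary. Let $\mu,\nu$ be ergodic invariant probability measures. Close up a $\mu$-typical trajectory of length $T$ and a $\nu$-typical trajectory of length $T'$ by short paths. Their linking number, divided by $TT'$, tends to a limit $\lk(\mu,\nu)$. If both measures are carried by the same orbit $P$ of period $T$, one sets instead $\lk(\mu,\nu)=(\rot(P)+sl(P))/T^2$. The flow is \emph{right-handed} if $\lk(\mu,\nu)>0$ for all $\mu,\nu$. In this case every finite collection of periodic orbits binds an open book whose pages are global surfaces of section \cite{Gh}.

\begin{example}
The Hopf flow is right-handed, since any two fibers link once. Florio and Hryniewicz \cite{FH} proved right-handedness for strictly convex hypersurfaces satisfying an inequality between curvature and return time, and for geodesic flows of $0.7225$-pinched two-spheres. Spheres of revolution are treated in \cite{DR}.
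\end{example}

Hryniewicz, Salom\~ao, and Siefring \cite[Question 1]{HSS} asked whether every dynamically convex Reeb flow on $S^3$ is right-handed. We show that this is true in the convex case and false in general. A compact hypersurface is called \emph{strictly convex} if its second fundamental form is positive definite.

\begin{theorem}\label{A}
The Hamiltonian flow on every strictly convex hypersurface in $\R^4$ is right-handed.
\end{theorem}

We say that $\lambda$ has \emph{positive mean rotation} if there are $c,C>0$ such that, along every trajectory of length $T$, the linearized flow turns every non-zero vector of $\xi$ at least $cT-C$ times. Theorem \ref{A} is a special case of the following statement, proved in Section \ref{sec:pos}.

\begin{theorem}\label{B}
If $\lambda$ is dynamically convex and has positive mean rotation, then its Reeb flow is right-handed.
\end{theorem}

The second hypothesis cannot be omitted, as we show in Section \ref{sec:neg}.

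\begin{theorem}\label{Cex}
There is a dynamically convex contact form of class $C^\infty$ on $S^3$ whose Reeb flow is not right-handed. It has unknotted periodic orbits of arbitrarily large period, which accumulate on an invariant measure of zero asymptotic self-linking.
\end{theorem}

In the presence of symmetries we obtain the following. For the flows of Theorem \ref{B}, it removes the conditions on the knot type and the self-linking number from the existence results in \cite{Ki}.

\begin{theorem}\label{Sym}
Let $\lambda$ be as in Theorem \ref{B}, and let $G$ be a finite group of diffeomorphisms $g$ with $g^*\lambda=\pm\lambda$. Every non-empty $G$-invariant link of periodic orbits binds an open book whose pages are global surfaces of section and are permuted by $G$. Each anti-contact involution in $G$ leaves exactly two pages invariant. In particular, every symmetric periodic orbit bounds an invariant global surface of section, which is a disk if the orbit is unknotted.
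\end{theorem}

\begin{remark}
We prove Theorem \ref{B} by closing up trajectories without losing dynamical convexity. It then suffices to show that periodic orbits link positively, which we do by induction. If all shorter orbits link positively with $P$, then $P$ is a fibered knot supporting $\xi$ (Section \ref{sec:Nielsen}). Such an orbit is the positive end of a pseudoholomorphic curve (Section \ref{sec:Fred}), and it inherits positive linking from the negative ends. The second variation argument in Section \ref{sec:Fred} adapts Shevchishin's saddle point property for closed curves \cite{Sh}.

The example in Theorem \ref{Cex} is an infinite cascade of cables, of the kind studied in \cite{GST}. To make it smooth we use an idea of Turaev \cite{Tu}: after rescaling, tiny perturbations of a long return map become arbitrary products of H\'enon-like maps.
\end{remark}

\noindent
{\bf Further discussion.} In our example right-handedness fails because a linking number vanishes. We do not settle the following question.
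\begin{quote}
\emph{Is $\lk(\mu,\nu)\geq0$ for every dynamically convex Reeb flow on $S^3$?}
\end{quote}

\section{Applications}

Right-handedness does not depend on the time parametrization, so our results apply to regularized energy levels.

\subsection{The restricted three-body problem and Hill's lunar problem}
Consider a bounded component of an energy level below the first critical value, regularized and lifted to $S^3$. It is strictly convex in suitable symplectic coordinates in Hill's lunar problem \cite{LS2}. The same is true in the planar circular restricted three-body problem for equal masses \cite{LS1} and in the parameter range of \cite{AFFHK}. We conclude the following.

\begin{theorem}
In each of these cases the lifted flow is right-handed, and every symmetric periodic orbit bounds an invariant global surface of section.
\end{theorem}

\subsection{The H\'enon--Heiles system}
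For energies in $(0,1/6)$ the bounded component of the energy level is strictly convex, see \cite[Section 2.3]{Ki}. Its flow is therefore right-handed, and Theorem \ref{Sym} applies to its dihedral symmetry group.

\subsection{Finsler geodesic flows}
Suppose that a Finsler metric on $S^2$ has reversibility $r$ and flag curvature $(r/(r+1))^2<K\leq1$. Its geodesic flow lifts to a dynamically convex flow on $S^3$, see \cite{HP} and \cite[Section 2.2]{Ki}. The Jacobi equation $\ddot y+Ky=0$ shows that the mean rotation is positive. Hence the lifted flow is right-handed.

\section{Preliminaries}

\subsection{Disk maps and braids}\label{sec:disk}
Let $P_0$ be an unknotted periodic orbit. Blowing up $S^3$ along $P_0$ gives a solid torus, to which $R$ extends smoothly. We call $\lambda$ \emph{adapted} to $P_0$ if the solid torus can be identified with $\D\times\R/\Z$ so that $R$ is positively transverse to the disks and the circles $\{\mathrm{pt}\}\times\R/\Z$ on the boundary are meridians of $P_0$. Then $sl(P_0)=-1$. This condition is $C^\infty$-open among forms having $P_0$ as an orbit. Every dynamically convex form is adapted to some $P_0$, see \cite{HWZ} and \cite[Section 2.3]{FH}.

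The flow of an adapted form defines an isotopy $f_t$ of $\D$ from the identity to the return map $f$. The \emph{degree} of an orbit $P\ne P_0$ is its period under $f$, that is, $\deg P=\lk(P,P_0)$. We put $\deg P_0=0$.

For $a\neq b$ let $W(a,b)\in\R$ be the number of turns of $f_t(a)-f_t(b)$, $t\in[0,1]$. This function is bounded and continuous off the diagonal. The linking number of two orbits is the sum of $W$ over all pairs of their points. The \emph{writhe} $\wri(P)$ is the sum of $W$ over ordered pairs of distinct points of $P$. Projection along $R$ identifies $T\D$ with $\xi$, and the constant framing of $T\D$ turns once along a meridian of $P_0$. Therefore
\begin{equation}\label{eq:sl}
sl(P)=\wri(P)-\deg P.
\end{equation}
Ergodic measures $\mu,\nu$ on $S^3\setminus P_0$ induce $f$-invariant probability measures $\bar\mu,\bar\nu$. Unless both are carried by one periodic orbit, $\lk(\mu,\nu)$ is a positive multiple of $\iint W\,d\bar\mu\,d\bar\nu$, see \cite{GG}.

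\begin{lemma}\label{lem:insert}
Let $\lambda$ be adapted to $P_0$, and fix a small flow box starting at an interior point of $\D$. Let $g_t$ be a Hamiltonian isotopy with compact support in its base. If the Hamiltonian $H$ and the vector field $X_H$ are sufficiently $C^0$-small, then there is a tight form adapted to $P_0$, equal to $\lambda$ outside the box, whose isotopy is homotopic to $g_t$ followed by $f_t$.
\end{lemma}
\begin{proof}
In the box $\lambda=dt+\lambda_0$, where $\lambda_0$ is a form on the base. Run the isotopy inside the time interval of the box and take $\lambda+H\,dt$. The kernel of its differential is spanned by $\p_t+X_H$, on which the form equals $1+H+\lambda_0(X_H)>0$. The same holds for $sH$, $s\in[0,1]$, so tightness follows from Gray's theorem.
\end{proof}

\subsection{Pseudoholomorphic curves}\label{sec:curves}
Let $\lambda$ be non-degenerate. Fix an $\R$-invariant almost complex structure $J$ on $\R\times S^3$ with $J\p_r=R$ which is $d\lambda$-compatible on $\xi$. By a \emph{curve} we mean a connected non-constant punctured pseudoholomorphic curve of finite energy and any genus. An eigenfunction of the asymptotic operator of an orbit $P$, possibly multiply covered, has winding number at least $\lceil\rot(P)\rceil$ if its eigenvalue is positive. Such eigenfunctions describe the approach at negative punctures \cite{HWZII}. We also use positivity of intersections and the compactness theorem of \cite{BEHWZ}.

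\section{Nielsen theory}\label{sec:Nielsen}

\begin{proposition}\label{prop:fibered}
Let $\lambda$ be adapted to $P_0$ with $\rot(P_0)>1$, and let $P$ be an orbit of degree $n\geq1$. Assume that $\lk(Q,P)>0$ for all orbits $Q$ of degree less than $n$. Then $P$ is a fibered knot, and its fiber $S$ satisfies $sl(P)=-\chi(S)$.
\end{proposition}

The bound on the degree comes from a lemma on graph maps. Let $\Gamma$ be a finite connected graph with a base vertex $*$. Let $g\colon\Gamma\to\Gamma$ fix $*$, and send vertices to vertices and edges to edge paths. We call $(\Gamma,g)$ \emph{taut} if the components of $\Gamma\setminus\{*\}$ are contractible and, for all edges $e$ and all $j$, the path $g^j(e)$ rests or backtracks only at $*$.

The components of $\Gamma\setminus\{*\}$ are called \emph{nodes}, and those of $\Gamma\setminus g^{-1}(*)$ are called \emph{arrows}. Each arrow lies in one node and is mapped into one node, so nodes and arrows form a directed graph. A \emph{transition} $e\to e'$ is an occurrence of the edge $e'$ in $g(e)$, and a \emph{cycle} is a closed sequence of transitions. A \emph{weight} is an integer-valued function on the set of arrows. It assigns a mean weight to every cycle and to every periodic vertex other than $*$.

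\begin{lemma}\label{lem:graph}
Let $(\Gamma,g)$ be taut, with first Betti number $r$, with at most $r$ vertices other than $*$, and with at least one cycle. For any weight, the minimal mean weight of the cycles is attained by a cycle of length at most $r$ or by a periodic vertex of period at most $r$.
\end{lemma}
\begin{proof}
We first describe a reduction. Given a weight $w$, multiply it by a positive integer and subtract a constant so that the minimal mean weight is $0$. On the wedge at $*$ of the copies $\Gamma\times\{h\}$, $h\in\Z$, define
\[
\tilde g(x,h)=(g(x),h+w(x)),\qquad \tau(x,h)=(x,h+1).
\]
Let $A$ be the union of the sets $\tilde g^i(\Gamma\times\{h\})$ with $i,h\geq0$. It is a connected subgraph, and $\tilde g$ and $\tau$ map it into itself. No cycle has negative weight, so every edge $e$ and every vertex $v\neq*$ has a lowest copy in $A$, at height $h(e)$ or $h(v)$.

Collapse $\tau A$ to the base point. The quotient $\Gamma'=A/\tau A$ is connected and has the same edges and vertices as $\Gamma$, hence the same Betti number. The induced map $g'$ is taut. An end of $e$ stays attached to $v$ if $h(e)=h(v)$, and moves to $*$ otherwise. Every transition $e\to e'$ satisfies $h(e')\leq h(e)+w$, and it survives exactly when equality holds. Thus the cycles of $g'$ are the cycles of $g$ of minimal mean weight. Periodic vertices $v\ne*$ of $g'$ are periodic for $g$, with this same mean weight.

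Apply the reduction to the given weight. Then continue with other weights as long as this lowers the number of transitions or the number of edge ends away from $*$. We denote the final system again by $(\Gamma,g)$. It suffices to find in it any cycle of length at most $r$ or any periodic vertex other than $*$.

For every weight on the final system, $h$ is constant on nodes and the normalized weight is its coboundary. So the first cohomology of the graph of nodes and arrows is spanned by the constant weight. This graph therefore has exactly one circuit, and all cycles run along it.

Assume that $*$ is the only periodic vertex, so that $g^r$ sends all vertices to $*$. By a \emph{loop} we mean a path from $*$ to $*$ through one node, without backtracking. A loop is embedded and non-zero in homology. If $e$ lies on a cycle, then $g^r(e)$ contains a loop $\ell$ through an edge of that cycle. Each $g^i(\ell)$ is a product of loops, at least one of which lies in a node of the circuit. A loop meets an arrow in a connected set, because nodes are trees, and no sequence of arrows can leave the circuit and return to it. By induction, $g^i(\ell)$ contains exactly one loop in a node of the circuit. Since $H_1(\Gamma)$ is the direct sum of the contributions of the nodes, $g_*^i[\ell]\neq0$ for all $i$.

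Hence $g_*$ is a non-nilpotent $r\times r$ matrix, and $\operatorname{tr}g_*^j\neq0$ for some $1\le j\leq r$. As $g$ is nilpotent on $C_0(\Gamma,*)$, the trace of $g^j$ on $C_1(\Gamma)$ is non-zero as well. This gives a cycle of length $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fibered}]
If $n=1$, then $P$ is unknotted and $sl(P)=-1$. Let $n\geq2$, and blow up $\D$ at the points of $P$. The mapping torus of the resulting map is the exterior $M$ of $P\cup P_0$. Put $e=\lk(\cdot,P)\in H^1(M)$. Then $e>0$ on all closed orbits in $M$ of degree less than $n$. In the interior this is the hypothesis. On the torus of $P_0$ it follows from $\rot(P_0)+sl(P_0)>0$. On the torus of $P$ there are no such orbits.

Let $\Phi$ be the Nielsen--Thurston normal form of the blown-up map. Each piece $F$ is a disk with $m\geq2$ holes. If $k$ is the period of $F$, then $\Phi^k$ permutes the holes cyclically, and $km\leq n$. By \cite[Section 3]{JG}, a fixed point of an iterate of $\Phi$ lies in an essential Nielsen class if it belongs to a pseudo-Anosov piece, boundary included, or if it is the center of a non-trivial rotation of a periodic piece. Its closed orbit is then freely homotopic in $M$ to a closed orbit of $R$. If its degree is less than $n$, it follows that $e$ is positive on it.

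We claim that $e$ is dual to a cross section of the suspension flow of $\Phi^k|_F$. By \cite{Fr} it suffices to show that $e$ is positive on all homology directions. If $\Phi^k|_F$ is periodic, it is a rotation. All its orbits are then homologous to multiples of the central one, which has degree $k<n$, and the claim follows.

Suppose that $\Phi^k|_F$ is pseudo-Anosov. By \cite{BH} it is represented by a map of a spine of $F$ which permutes $m$ circles around the holes, and whose iterates are immersions on edges. All vertices off the circles have valence at least $3$. The edges not eventually mapped into the circles index a Markov partition. Their cycles are thus homotopic to closed orbits, and they generate the cone of homology directions \cite{Fr}. Collapse all the circles to a single point $*$. This gives a taut system with $r=m-1$ and at most $m-2$ other vertices. The nodes are contractible, so they lift to the cyclic cover defined by $e$, and $e$ is represented by a weight.

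By Lemma \ref{lem:graph}, the minimal mean value of $e$ is attained by a cycle or a vertex of period $j\leq m-1$. A cycle gives a fixed point of $\Phi^{kj}$ in $F$. A periodic vertex does too. Indeed, it has a periodic edge germ, so the corresponding lift of $\Phi^{kj}$ to the universal cover of $F$ has a periodic point. The lift then has a fixed point, by Brouwer's translation theorem if the periodic point is interior and by monotonicity if it lies on a boundary line. Since $kj<n$, the minimal mean value is positive. This proves the claim.

The fibrations of adjacent pieces induce the same class on their common torus, so they fit together to a fibration of $M$ dual to $e$. The flow identifies the tangent planes of the fiber with $T\D$. The Euler characteristic of the fiber is therefore the total winding, in the constant framing, of its outward normal along the boundary. The contributions of the interior tori cancel. The $n$ meridians of $P_0$ contribute $0$, and the Seifert longitude of $P$ contributes $-\wri(P)$. Filling in $P_0$, we obtain a fibration of $S^3\setminus P$ whose fiber has Euler characteristic $n-\wri(P)=-sl(P)$.
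\end{proof}

\section{Fredholm theory}\label{sec:Fred}

\begin{proposition}\label{prop:curve}
Let $\lambda$ be tight and non-degenerate. Let $P$ be an orbit with $\rot(P)>1$ which is a fibered knot whose fiber $S$ satisfies $sl(P)=-\chi(S)$. For every $x\in S^3\setminus P$ there is a curve in $\R\times S^3$, different from $\R\times P$, whose only positive puncture is asymptotic to $P$ and which has a negative puncture or meets $\R\times\{x\}$.
\end{proposition}

By \cite[Corollary 1.2 and Theorem 1.6]{EV}, a fibered transverse knot in the tight three-sphere with $sl=-\chi$ is the binding of a supporting open book. So $\xi$ has a contact form $\alpha$ which is positive on $P$, with $d\alpha>0$ on the pages. Place a page in $\{0\}\times S^3$ and bend a thin collar of its boundary upwards until it agrees with $\R\times P$. The forms $dr\wedge\alpha$ and $d\alpha$ are non-negative on the resulting surface $S_0$ and never vanish together. Hence $S_0$ is symplectic.

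We identify the symplectization with $\C^2\setminus\{0\}$. Choose a compatible almost complex structure $\hat J$ on $\C^2$ which equals $J$ outside a compact set and makes $S_0$ holomorphic. If $g_0$ is the genus of $S_0$, its Fredholm index is at least $2g_0+2$. Being immersed, it is regular by automatic transversality \cite{W1}, and it persists under small perturbations of $\hat J$.

Let $B\subset\C^2$ be a large open ball, and let $J'$ be a small generic perturbation of $\hat J$ in $B$. Denote by $\mathcal M\neq\emptyset$ the space of $J'$-curves $u\colon\dot\Sigma\to\C^2$ of genus at most $g_0$ which meet $B$ and have a single puncture, asymptotic to $P$. These curves are somewhere injective. For generic $J'$ they are regular, and the section $(u,z)\mapsto du(z)$ over the universal curve is transverse to zero. For the latter see \cite{OZ} or \cite[Appendix A]{W2}; the argument is not affected by punctures.

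We recall some facts from \cite[Section 3]{W1}. The image of $du$ spans a line bundle $T_u\subset u^*T\C^2$. The quotient $N$ carries a Cauchy--Riemann operator $D^N$. It is surjective if $u$ is regular, and its kernel consists of the normal parts $\eta^N$ of the vectors $\eta\in T_u\mathcal M$. At a zero $z$ of $du$ the derivative $d\eta(z)$ is complex linear, and the derivative of $du$ takes values in $T_u$. The transversality above thus implies
\begin{equation}\label{eq:jet}
du(z)=0\quad\Longrightarrow\quad (d\eta(z))^N\neq0\ \text{ for some }\eta\in T_u\mathcal M.
\end{equation}

\begin{lemma}\label{lem:max}
Let $h$ be a smooth real function defined near $u(p)$, with $dh\neq0$. Then $(u,p)$ is not a local maximum of the function $H(u,z)=h(u(z))$ on the universal curve.
\end{lemma}
\begin{proof}
Assume that it is, and put $\ell=dh(u(p))$. Near $p$ we have $u(z)=u(p)+z^kb+O(|z|^{k+1})$, where $b$ spans $T_u$. So $\ell$ vanishes on $T_u$ and defines a non-zero functional on $N_p$. The Hessian of $H$ is semidefinite, so any vector on which it vanishes lies in its kernel.

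Suppose that $du(p)=0$. Then $h\circ u$ is constant up to $O(|z|^3)$, and $T_p\dot\Sigma$ lies in the kernel of the Hessian. But the mixed derivative in the directions $v\in T_p\dot\Sigma$ and $\eta$ is $\ell(d\eta(p)v)$. This contradicts \eqref{eq:jet}.

Now let $du(p)\neq0$. The functional $\zeta\mapsto\ell(\zeta(p))$ vanishes on $\ker D^N$. Hence there is an $N^*$-valued $(1,0)$-form $\psi$ with
\begin{equation}\label{eq:psi}
\ell(\zeta(p))=\operatorname{Re}\int\psi\wedge D^N\zeta
\end{equation}
for all decaying sections $\zeta$ of $N$. It solves the adjoint Cauchy--Riemann equation away from $p$, has a simple pole at $p$, and decays at the puncture.

Let $Z$ be the number of zeros of $du$, counted with multiplicity. In the global trivialization of $\xi$ we have $c_1(u^*T\C^2)=0$ and $c_1(T_u)=\chi(\dot\Sigma)+Z$, so that $c_1(T^*\dot\Sigma\otimes N^*)=Z$. The conjugate of $\psi$ is asymptotic to an eigenfunction with positive eigenvalue. The winding of $\psi$ at the puncture is therefore at most $-\lceil\rot(P)\rceil\leq-2$, and $\psi$ has at most $Z-1$ zeros. Consequently there is a zero $z_0$ of $du$ with
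\[
d:=\operatorname{ord}_{z_0}\psi<\operatorname{ord}_{z_0}du .
\]
In a holomorphic coordinate centered at $z_0$, write $\psi=z^d(\psi_0+o(1))\,dz$ with $\psi_0\neq0$.

For $a\in\C$ let $v_a$ be the vector field $az^{-d-1}\p_z$, cut off outside a small disk around $z_0$. For any curve $(u',j')$, the pair $(du'(v_a),\mathcal L_{v_a}j')$ solves the linearized equation away from $z_0$, since it is an infinitesimal reparametrization. For our curve $(u,j)$ the section $\xi_a=du(v_a)$ is bounded, so its singularity is removable. We let the complex structure vary in a finite-dimensional family, constant near $p$, $z_0$, and the puncture, which contains a Teichm\"uller slice and the directions $\mathcal L_{v_a}j$. The parametrized solutions form a manifold on which $h(u(p))$ has a local maximum, and $\xi_a$ is tangent to it.

Take a path $(u_s,j_s)$ in this manifold with initial velocity $\eta$, and extend $\xi_a$ to tangent vectors $\xi_{a,s}$ along it. The difference $\xi_{a,s}-du_s(v_a)$ solves the linearized equation at $u_s$ away from $z_0$, with some variation of $j_s$. Both the difference and this variation vanish at $s=0$. Hence the derivative
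\[
\zeta=\p_s\xi_{a,s}|_{s=0}-d\eta(v_a)
\]
satisfies $D^N\zeta^N=0$ away from $z_0$. Since $\xi_a$ and $v_a$ vanish near $p$, we have $\operatorname{Hess}H(\eta,\xi_a)=\ell(\zeta(p))$. Apply \eqref{eq:psi} to $\zeta^N$, cut off near $z_0$, and shrink the cut-off region. Only a residue remains:
\[
\operatorname{Hess}H(\eta,\xi_a)=\operatorname{Re}\big(\kappa\,a\,\psi_0(\p_z\eta(z_0))\big),
\]
where $\kappa\neq0$ is a universal constant.

The vector $\p_z\xi_a(z_0)$ is complex linear in $a$. So $\operatorname{Hess}H(\xi_a,\xi_a)=\operatorname{Re}(\kappa'a^2)$ for some $\kappa'\in\C$, and semidefiniteness forces $\kappa'=0$. Then all $\xi_a$ lie in the kernel of the Hessian. Thus $\psi_0(\p_z\eta(z_0))=0$ for all $\eta$, contradicting \eqref{eq:jet}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curve}]
Assume that there is no such curve with a negative puncture. Let $K\subset B$ be the non-empty set of points lying on curves of $\mathcal M$. We claim that $K$ is closed in $B$. Curves through points converging to $y\in B$ have a limit building whose bottom level contains $y$. By assumption, its upper levels consist of trivial cylinders and constant components. Every non-constant component has a positive puncture. So the bottom level has exactly one non-constant component, which belongs to $\mathcal M$ and contains $y$.

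If $K\neq B$, some round ball in $B$ meets $K$ only along its boundary. Minus the distance from its center then contradicts Lemma \ref{lem:max}. Hence $K=B$.

Now let $B$ exhaust $\C^2$ and let $J'\to\hat J$. We obtain curves of bounded genus through points $(r_k,x)$ with $r_k\to\infty$. An upper level of their limit meets $\R\times\{x\}$, so it has a non-trivial component. The highest such component has $P$ as its only positive limit. By assumption it has no negative puncture. It is then the only non-trivial component, and it meets $\R\times\{x\}$.
\end{proof}

\section{Proof of Theorems \ref{A}, \ref{B}, and \ref{Sym}}\label{sec:pos}

We first combine the two preceding sections.

\begin{proposition}\label{prop:link}
Let $\lambda$ be dynamically convex. Any two distinct periodic orbits $P,Q$ satisfy $\lk(P,Q)\geq1$ and $sl(P)\geq-1$.
\end{proposition}
\begin{proof}
Let $\lambda$ be adapted to $P_0$, and put $n=\deg P$. A $C^\infty$-small perturbation makes $\lambda$ non-degenerate and keeps $P_0,P,Q$ as orbits, as in \cite{HWZ,Hr}. Orbits of degree at most $n$ have bounded period. So they still have $\rot>1$, and there are now finitely many of them. Order them by degree, and then by period. We show by induction that each such orbit $P'$ has $sl(P')\geq-1$ and links positively with every other orbit $Q'$, of any degree.

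This is clear for $P_0$. For $P'\neq P_0$, Proposition \ref{prop:fibered} applies by the induction hypothesis and gives $sl(P')\geq-1$. Let $u$ be the curve provided by Proposition \ref{prop:curve} for a point $x\in Q'$. Its negative limits are $m_i$-fold covers of orbits $P_i$, whose periods are smaller than that of $P'$. An end converging to the $m$-fold cover of $P_0$ links $P_0$ at least $\lceil m\,\rot(P_0)\rceil-m>0$ times. Positivity of intersections with $\R\times P_0$ thus gives $\deg P_i\leq\deg P'$. Hence all $P_i$ precede $P'$.

If $Q'$ is one of the $P_i$, then $\lk(P',Q')>0$ by induction. Otherwise
\[
\lk(P',Q')=u\cdot(\R\times Q')+\sum_i m_i\,\lk(P_i,Q').
\]
All terms on the right are non-negative, and at least one is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\mu,\nu$ be ergodic. If both are periodic, then $\lk(\mu,\nu)>0$ by Proposition \ref{prop:link}. If only one is periodic and it is carried by $P_0$, the inequality is clear. We next treat the case in which neither is periodic.

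Choose interior non-periodic points of $\operatorname{supp}\bar\mu$ and $\operatorname{supp}\bar\nu$ on different orbits, and coordinates on $\D$ in which $d\lambda$ is constant near both points. Let $U,U'$ be small round disks around them. By shrinking the disks we can make the minimal return time $T_0$ to $U\cup U'$ as large as we like. Let $F$ and $F'$ be the first return maps to $U$ and $U'$. Take $a\in U$ and $b\in U'$ on different orbits, with $F(a)=f^k(a)$ and $F'(b)=f^l(b)$.

We close up both orbit segments by a Hamiltonian isotopy in $U\cup U'$. In $U$, take a smaller concentric disk containing all points of the two segments which lie in $U$. Turn it twice clockwise, with a radial cut-off. Then push $F(a)$ to $a$ along at most two line segments, with support so thin that it misses the points $f^j(b)$, $0\leq j\leq l$. Afterwards do the same in $U'$, with the roles of $a$ and $b$ exchanged.

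Each push can be taken affinely conjugate to one fixed model, and linear conjugation changes the turning of tangent vectors by less than one turn. Hence the whole isotopy turns tangent vectors at most $C_0$ times, where $C_0$ is universal. Its Hamiltonian and its vector field tend to zero with the radii, uniformly in $a$ and $b$. Let $\lambda'$ be the form given by Lemma \ref{lem:insert}. A periodic orbit of $\lambda'$ which visits $U\cup U'$ exactly $v\geq1$ times has rotation number at least $v(cT_0-C')$, with $C'$ independent of all choices. The other periodic orbits are unchanged. We fix $U$ and $U'$ so small that $cT_0-C'>1$. Then $\lambda'$ is dynamically convex for all $a,b$. By Proposition \ref{prop:link}, the two closed-up segments have linking number at least $1$.

Let $A(y,z)$, $y\in U$, $z\in\D\setminus\{y\}$, be a bounded measurable branch of $\frac1{2\pi}\arg(y-z)$ which is continuous in $y$ if $z\notin U$ and has values in $[0,1)$ if $z\in U$. Define $A'$ in the same way for $U'$. During the isotopy in $U$, the strand of $a$ turns around $z=f^j(b)$ at most $A(a,z)-A(F(a),z)$ times. Indeed, equality holds if $z\notin U$, and the number of turns is less than $-1$ if $z\in U$. Therefore
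\begin{align*}
1\leq\sum_{i=0}^{k-1}\sum_{j=0}^{l-1}W(f^ia,f^jb)&+\sum_{j=1}^{l}\big(A(a,f^jb)-A(Fa,f^jb)\big)\\
&+\sum_{i=0}^{k-1}\big(A'(b,f^ia)-A'(F'b,f^ia)\big).
\end{align*}
This holds for $\bar\mu\times\bar\nu$-almost all $(a,b)\in U\times U'$, and we integrate. The second sum has integral zero because $F$ preserves $\bar\mu|_U$, and the third because $F'$ preserves $\bar\nu|_{U'}$. Kac's formula now gives
\[
\iint W\,d\bar\mu\,d\bar\nu\geq\bar\mu(U)\,\bar\nu(U')>0 .
\]
If $\mu$ is periodic and $\nu$ is not, the same argument works with $U$ a single point of the periodic orbit and no perturbation there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The hypersurface is dynamically convex by \cite{HWZ}. Identify $\R^4$ with the quaternions, and let $n$ be the unit normal and $\mathrm{II}$ the second fundamental form. In the global frame $(jn,kn)$, the linearized flow turns a unit vector $v$ with speed a positive multiple of $\mathrm{II}(v,v)+\mathrm{II}(in,in)$, see \cite{GRS}. So the mean rotation is positive, and Theorem \ref{B} applies.
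\end{proof}

\begin{proof}[Proof of Theorem \ref{Sym}]
Blow up $S^3$ along the link $L$. By Theorem \ref{B}, the class $e=\lk(\cdot,L)$ is positive on all invariant measures, including those on the boundary tori. Hence it is represented by a closed form $\beta$ with $\beta(R)>0$, see \cite{Fr}. Near each component of $L$ the rotation number relative to $e$ is positive. So there are polar coordinates $(t,r,\theta)$, $\theta\in\R/\Z$, in which $d\theta(R)>0$ and $\beta=d\theta+dk$ for a function $k$. Since $R(\log r)$ is bounded, we can cut off $k$ by a slowly varying function of $\log r$ and keep $\beta(R)>0$. We may thus assume that $\beta$ is positive on the meridians of the boundary.

Write $g^*\lambda=\epsilon(g)\lambda$. Then $g$ multiplies $R$, the class $e$, and the orientation of the meridians by $\epsilon(g)$. The average of the forms $\epsilon(g)g^*\beta$ therefore represents $e$ and is positive on $R$ and on the meridians. Its primitive $\pi\colon S^3\setminus L\to\R/\Z$ is an open book whose pages are global surfaces of section, and $\pi\circ g=\epsilon(g)\pi+\mathrm{const}$. If $\epsilon(g)=-1$, exactly two pages are invariant. Finally, the fiber of an unknot is a disk.
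\end{proof}

\section{Proof of Theorem \ref{Cex}}\label{sec:neg}

We construct recurrences
\begin{equation}\tag{$E_n$}
z_{i-1}+z_{i+1}=c_nz_i+p^n_i(z_i),\qquad i\in\Z,
\end{equation}
for $n\geq0$, such that $(E_n)$ contains a rescaled copy of $(E_{n+1})$. The functions $p^n_i$ depend only on $i$ modulo $3$. The \emph{index} of a solution of period $3\ell$ is the number of negative eigenvalues of the operator
\[
(Lv)_i=-v_{i-1}+\big(c_n+(p_i^n)'(z_i)\big)v_i-v_{i+1},\qquad i\in\Z/3\ell .
\]

\subsection{The recurrences}
Let $q_0$ be a large multiple of $3$, and set
\[
q_n=q_0+3n,\qquad\omega_n=\frac{2\pi}3\Big(1+\frac1{q_n}\Big),\qquad c_n=2\cos\omega_n .
\]
Then $-1-4/q_n<c_n<-1-1/q_n$. For the linear recurrence, with $p^n=0$, the eigenvalues of $L$ are $c_n-2\cos(2\pi k/3\ell)$, so the index is at least $3$. We omit the subscript $n$ when possible. Constants $C$ and implied constants do not depend on $n$ or $q_0$.

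The sequence $a_i=\cos(\omega i+\vartheta)$ solves the linear recurrence and has period $3q$.

\begin{lemma}\label{lem:sep}
The phase $\vartheta$ can be chosen so that, for all $i$, the numbers
\[
a_i,\qquad a_{i+3k}-a_i\quad(k\not\equiv0),\qquad a_{i-1+3k}+a_{i+1+3k'}-ca_i\quad((k,k')\not\equiv(0,0))
\]
have absolute value at least $q^{-6}$. Here congruences are modulo $q$.
\end{lemma}
\begin{proof}
These are $O(q^3)$ sinusoidal functions of $\vartheta$. It suffices to show that each has amplitude at least $q^{-2}/C$, for then each excludes a set of phases of measure $O(q^{-4})$. Only the third family needs an argument. With $\zeta=e^{2\pi\mathrm i/q}$, the amplitude is
\[
\big|e^{-\mathrm i\omega}(\zeta^k-1)+e^{\mathrm i\omega}(\zeta^{k'}-1)\big|.
\]
If $k'\not\equiv\pm k$, the moduli of the two summands differ by at least $q^{-2}/C$. If $k'\equiv k$, the amplitude is $|c||\zeta^k-1|$. If $k'\equiv-k$, it is $4|\sin(\pi k/q)\sin(\pi k/q-\omega)|$. Here $\pi k/q-\omega=\pi(3k-2q-2)/3q$, and the numerator $3k-2q-2$ is not divisible by $3$.
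\end{proof}

Put
\[
\delta=q^{-10},\qquad\eta=6^{-11}\delta,\qquad\epsilon=q^{-12},\qquad\kappa=\frac{\sinh1}{\sinh q},\qquad I_i=[a_i-\delta,a_i+\delta].
\]
We call a site $i$ a \emph{well} if $q$ divides $i$, so that there are three wells per period of $a$. Define
\[
\sigma_i=\frac{2\sinh(q-1)}{\sinh q}+\kappa c_{n+1}\ \text{ at wells},\qquad\sigma_i=2\cosh1\ \text{ elsewhere}.
\]
Choose odd smooth functions $\psi_i$ with $|\psi_i'|\leq4$ and $|\psi_i^{(r)}|\leq C_r\delta^{1-r}$ such that
\begin{itemize}
\item $\psi_i(u)=\sigma_iu$ for $|u|\leq\eta$, and $\psi_i(u)=c_nu$ for $|u|\geq\delta$;
\item $\psi_i'$ is non-increasing on $[0,\delta/2]$ and negative on $[2\eta,\infty)$.
\end{itemize}
We define $p^n$ in terms of $p^{n+1}$ by
\begin{equation}\label{eq:def}
\begin{gathered}
\Psi_{kq}(u)=\psi_{kq}(u)+\kappa\epsilon\,p^{n+1}_k(u/\epsilon),\qquad\Psi_i=\psi_i\ \text{ off the wells},\\
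p^n_j(z)=\sum_{i\in\Z/3q,\ i\equiv j\ (3)}\big(\Psi_i(z-a_i)-c_n(z-a_i)\big).
\end{gathered}
\end{equation}
Unwinding \eqref{eq:def} expresses $p^n$ as a series. In the $C^r$-norm, the terms created at level $m$ are bounded by $C_rq_m^{10r}$. Passing from level $m+1$ to level $m$ multiplies norms by at most $Ce^{-q_m}q_m^{12r}$, which tends to zero. Hence the series converges in $C^\infty$. The function $p^n_j$ is supported in the intervals $I_i$ with $i\equiv j$ modulo $3$, which lie in $[-2,2]\setminus\{0\}$. It vanishes at their centers and has integral zero over each of them. Moreover $|p_j^n|\leq C\delta$ and $|\Psi_i'|\leq5$.

For $z=a+u$ with $|u|<q^{-6}/2$, the recurrence $(E_n)$ reads
\begin{equation}\label{eq:u}
u_{i-1}+u_{i+1}=\Psi_i(u_i).
\end{equation}
Suppose that $|u|\leq\eta$, and write $u_{kq}=\epsilon X_k$. Off the wells, \eqref{eq:u} says that
\begin{equation}\label{eq:lift}
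u_{kq+i}=\epsilon\,\frac{X_k\sinh(q-i)+X_{k+1}\sinh i}{\sinh q},\qquad0\leq i\leq q.
\end{equation}
At the wells it then says exactly that $X$ solves $(E_{n+1})$. In this case we call $z$ the \emph{lift} of $X$. The operator $L$ of $z$ is positive definite on sequences vanishing at the wells, and its Schur complement is $\kappa$ times the operator of $X$. So lifting preserves the index.

\subsection{The index estimate}

\begin{proposition}\label{prop:index}
For every $n$ and $\ell$, every solution of $(E_n)$ of period $3\ell$ has index at least $3$.
\end{proposition}
\begin{proof}
Among the solutions of index at most $2$, for all $n$, take one, $z$, with $\ell$ minimal. We show that $z$ is a lift, which contradicts minimality.

\emph{Step 1: after a shift by a multiple of $3$, we have $|z-a|<\delta/2$.}
At most five diagonal entries of $L$ are negative, since among six sites three are pairwise non-adjacent. Call a site $j$ \emph{marked} if $z_j\in I_i$ for some $i\equiv j$ modulo $3$. An unmarked site has diagonal entry $c<0$, so at most five sites are unmarked. Some site is marked, as otherwise the index would be that of the linear recurrence. At this site $|z_j|\geq q^{-6}/2$.

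Over $3q$ steps, $z$ stays within $O(q\delta)$ of a solution of the linear recurrence. After $3\ell$ steps the phase of that solution has moved by $2\pi\ell/q$. As $q\delta\ll q^{-7}$, periodicity forces $\ell\geq q$. Hence there are three consecutive marked sites. By Lemma \ref{lem:sep}, after a shift we have $z_i\in I_i$ at all three.

Put $u=z-a$ and $M_i=\max(|u_i|,|u_{i+1}|)$. While \eqref{eq:u} holds, $M_i$ changes by a factor of at most $6$ in each step. If $M_i\in[\delta/2,3\delta]$, then $M_i,M_{i+2},\dots,M_{i+10}$ lie between $2\eta$ and $q^{-6}/2$. This gives six negative diagonal entries, which is impossible. Since $M_i\leq\delta$ for some $i$, it follows that $M_i<\delta/2$ for all $i$. In particular $q$ divides $\ell$.

\emph{Step 2: we have $|u|\leq\eta$.}
Call a well \emph{active} if $|u|\leq2\epsilon$ there. At all other sites the diagonal entry of $L$ is $\psi_i'(u_i)\leq\sigma_i$. Let $L^0$ be the operator with diagonal entries $\sigma_i$. Its index is that of the linear recurrence at level $n+1$, which is at least $3$. So some well is active.

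The active wells cut $\Z/3\ell$ into segments. We consider the operators on each segment with zero boundary values. The index of $z$ is at least the sum of the indices of $L$ on the segments. If a segment has $m$ interior wells, the Schur complement of $L^0$ on it has the eigenvalues
\[
\kappa\Big(c_{n+1}-2\cos\frac{\pi k}{m+1}\Big),\qquad 1\leq k\leq m.
\]
For $m\geq4$ three of them are negative. Hence $m\leq3$ on every segment. For these $m$ the index of $L^0$ is $\min(m,2)$, and all the eigenvalues above have absolute value at least $\kappa/q_{n+1}$.

On a segment, let $b$ solve $L^0b=0$ with the boundary values of $u$. Then $|b|\leq Cq\epsilon<\eta$. The difference $v=u-b$ has zero boundary values and satisfies $L^1v=0$, where the diagonal entry $s_i$ of $L^1$ is the mean of $\psi_i'$ between $b_i$ and $u_i$. The monotonicity of $\psi'_i$ gives
\[
\psi_i'(u_i)\leq s_i\leq\sigma_i,\qquad\text{that is,}\qquad L\leq L^1\leq L^0 .
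\]
Suppose that $v\neq0$. Since $L^0$ is invertible, $s_i<\sigma_i$ at some site with $v_i\neq0$. There $\psi_i'(u_i)<s_i$, and so $\langle Lv,v\rangle<0$. Thus $L$ is negative definite on the span of $v$ and the negative eigenvectors of $L^1$. Its index on the segment is at least $\min(m+1,3)$.

The numbers $m+1$ add up to $3\ell/q\geq3$. Hence $v=0$ on some segment, and there $|u|\leq Cq\epsilon$. Continue $u$ over the next four wells by means of $(E_{n+1})$ and \eqref{eq:lift}. The continuation is $O(q\epsilon)$ and solves \eqref{eq:u}, so it equals $u$. Thus $L^0u=0$, and hence $v=0$, on the next segment too. Going around, we obtain $|u|\leq\eta$ everywhere. So $z$ is the lift of a solution of $(E_{n+1})$ of period $3\ell/q$.
\end{proof}

\subsection{The contact form}
Let $V_j$ be the compactly supported primitive of $p^0_j$, and let $\chi$ be a fixed compactly supported function equal to $1$ on $[-3,3]$. The generating functions
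\[
h_j(z,z')=-zz'+\tfrac12c_0z^2+\chi(z')V_j(z),\qquad j\in\Z/3,
\]
define three area-preserving twist maps of the plane. Their recurrence agrees with $(E_0)$ where $|z|\leq3$. Proposition \ref{prop:index} holds for it as well, with $L$ the Hessian of the action. Indeed, the first part of Step 1 only uses that the recurrence is linear up to $O(\delta)$, that it is linear if no site is marked, and that unmarked sites have negative diagonal entries. The rest of the proof takes place where $|z|\leq2$.

Outside a compact set each twist map is linear, and it is conjugate to the rotation by $\omega_0$. We orient the plane so that this rotation is positive, and we measure the turning of tangent vectors so that each twist map turns the vertical by less than half a turn. By Sturm oscillation theory for periodic Jacobi matrices \cite{Te}, a periodic orbit of index at least $3$ has rotation number greater than $1$.

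Take the ellipsoid whose axes $Q_0$ and $P_0$ have rotation numbers $1+1/q_0$ and $1+q_0$. It is adapted to $P_0$. Its return map is a rotation, which turns vectors $1+1/q_0$ times in the global trivialization, as does the product of the three linear maps. Replacing $V_j$ by $sV_j$, $s\in[0,1]$, shows that the product of our twist maps differs from this rotation by a compactly supported Hamiltonian isotopy. After rescaling the plane, we can insert the isotopy by Lemma \ref{lem:insert}. We obtain a smooth tight contact form $\lambda$, which is dynamically convex by the preceding discussion.

Lift the zero solution of $(E_n)$ successively to level $0$. This gives a periodic orbit $Q_n$ of degree $d_n=q_0\cdots q_{n-1}$. Lifting preserves the indices of all iterates, so $\rot(Q_n)=1+1/q_n$. Note that $Q_{n+1}$ is the lift of the solution $a$ of $(E_n)$.

We claim that every $Q_n$ is unknotted with $sl(Q_n)=-1$. This is true for $Q_0$. Deform $p^n$ linearly to zero, and redefine the lower levels by \eqref{eq:def}. Both $Q_n$ and $Q_{n+1}$ remain periodic orbits. At the end of the deformation $(E_n)$ is linear, and the lifts of $ta$, $0<t\leq1$, are periodic orbits of degree $d_{n+1}$ shrinking to $Q_n$. Hence $Q_{n+1}$ is the $q_n$-strand cable of $Q_n$ whose slope in the Seifert framing is $\rot(Q_n)+sl(Q_n)=1/q_n$. It is therefore unknotted, and
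\[
sl(Q_{n+1})=q_n\,sl(Q_n)+(q_n-1)=-1 .
\]

Let $\bar\mu$ be a weak limit of the uniform measures on the sets $Q_m\cap\D$. For fixed $n$ and all $m\geq n$, these measures give equal mass to $d_n$ disjoint compact sets, namely the shifts of the set of lifts of solutions of $(E_n)$ bounded by $2$. So $\bar\mu$ has no atoms. Since $W$ is bounded and continuous off the diagonal, \eqref{eq:sl} yields
\[
\iint W\,d\bar\mu\,d\bar\mu=\lim_{m\to\infty}\frac{\wri(Q_m)}{d_m^2}=\lim_{m\to\infty}\frac{d_m-1}{d_m^2}=0 .
\]
If the flow were right-handed, the ergodic decomposition of $\bar\mu$ would make this integral positive. This proves Theorem \ref{Cex}. \hfill$\square$

\end{document}
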